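\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\uL}{\mathbf{L}}
\newcommand{\uP}{\mathbf{P}}
\newcommand{\uR}{\mathbf{R}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\ux}{\mathbf{x}}
\newcommand{\htau}{\hat{\tau}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\et}{\quad\mbox{and}\quad}

\begin{document}

\title[Parametric geometry of numbers on generic submanifolds]
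{Parametric geometry of numbers\\ on generic submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Roy, every $n$-system describes, up to bounded difference, the
successive minima attached to some point of $\bR^{n-1}$. We ask which systems
occur when the point must lie on a submanifold or a fractal of dimension $k$.
We attach to each system a combinatorial cost. On almost every similar copy of
the given set, we show that all systems of cost less than $k$ occur and that no
system of cost greater than $k$ does. We also compute the Hausdorff and packing
dimensions of the corresponding sets of points. The exceptional null set does
not depend on the system, and for non-degenerate curves it is enough to use
translations. As an application, on almost every translate of a non-degenerate
curve of $\bR^d$, the singular points have dimension $1/(d+1)$ and the uniform
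exponents of totally irrational points fill the interval $[d,d+1/4]$, except
possibly its right end-point.
\end{abstract}

\maketitle

\section{Introduction}

Schmidt and Summerer \cite{SS2009,SS2013} encode the approximation properties of
a point of $\bR^d$ in the successive minima of a family of convex bodies. Roy
\cite{Ro2015} determined which functions arise in this way, up to bounded
difference. Das, Fishman, Simmons and Urba\'nski \cite{DFSU} then computed the
dimension of the set of points which produce a given function. Many questions of
Diophantine approximation, however, concern points whose coordinates are
dependent. Our purpose is to extend both theorems to points of a submanifold, or
of a fractal, in generic position.

Let $d\ge1$ and $n=d+1$. For $\theta\in\bR^d$ we put $\uu_\theta=(1,\theta)$ and,
for $q\ge0$, we define a Euclidean norm on $\bR^n$ by
\[
 \|\ux\|_{\theta,q}^2=\|\ux'\|^2+e^{2q}(\ux\cdot\uu_\theta)^2,
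 \qquad \ux=(x_0,\ux')\in\bR\times\bR^d .
\]
Let $L_{\theta,j}(q)$ be the logarithm of the $j$-th minimum of $\bZ^n$ for this
norm, and let $\uL_\theta=(L_{\theta,1},\dots,L_{\theta,n})$. This map is at
bounded distance from the one attached in \cite{Ro2015} to the unit vector
$\uu_\theta/\|\uu_\theta\|$.

An \emph{$n$-system} is a continuous piecewise linear map
$\uP=(P_1,\dots,P_n)$ on $[0,\infty)$ with the following properties. We have
$0\le P_1\le\cdots\le P_n$ and $P_1(q)+\cdots+P_n(q)=q$. On each interval of
linearity, one component $P_{r(q)}$ has slope $1$ and the others are constant.
Finally, $M_j=P_1+\cdots+P_j$ is convex on each interval where $P_j<P_{j+1}$.
These are the $(n,0)$-systems of \cite{Ro2015}. We put
\[
 \cD(\uP)=\{\theta\in\bR^d\,;\,\uL_\theta-\uP\text{ is bounded}\},
\]
and we write $\cD(\cF)$ for the union of these sets over a family $\cF$ of
$n$-systems. Roy's theorem says that the sets $\cD(\uP)$ are non-empty and cover
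$\bR^d$.

\begin{definition}
For $\Delta\ge0$, let $c_\Delta(q)$ be the largest index $j$ with $1\le j<r(q)$
and $P_{j+1}(q)-P_j(q)>\Delta$, or $0$ if there is none. The \emph{cost} of $\uP$
is
\[
 \kappa(\uP)=\lim_{\Delta\to\infty}\ \limsup_{q\to\infty}\frac{C_\Delta(\uP,q)}{q},
 \quad\text{where}\quad C_\Delta(\uP,q)=\int_0^qc_\Delta(t)\,dt.
\]
Given a real number $k$, we put $S_\Delta(\uP,q)=kq-C_\Delta(\uP,q)$ and, if
$\kappa(\uP)<k$,
\[
 \pi_k(\uP)=\lim_{\Delta\to\infty}\ \limsup_{q\to\infty}\
 \frac1q\inf_{t\ge q}S_\Delta(\uP,t).
\]
\end{definition}

Thus $c_\Delta$ counts the components which lie well below the moving one. It is
non-increasing in $\Delta$, so both limits exist.

\begin{definition}
\label{def:adm}
A pair $(K,G)$ is \emph{admissible of dimension $k$} in each of the following
cases.
\begin{itemize}
\item[(a)] $K$ is a Borel subset of $\bR^d$ whose Hausdorff and packing
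dimensions are both equal to $k$, and $G$ is the group of similarities of
$\bR^d$.
\item[(b)] $d\ge2$, $k=d-1$, $K$ is a smooth hypersurface whose Gaussian
curvature is not identically zero, and $G$ is the group of translations.
\item[(c)] $d\ge2$, $k=1$, $K$ is a smooth curve $\gamma$ for which
$\det(\gamma',\dots,\gamma^{(d)})$ is not identically zero, and $G$ is the group
of translations.
\end{itemize}
\end{definition}

Case (a) includes all $C^1$ submanifolds and all self-similar sets. Our main
result is the following.

\begin{theorem}
\label{thm}
Let $(K,G)$ be admissible of dimension $k$. Almost every $g\in G$, for Haar
measure, has all of the following properties.
\begin{itemize}
\item[(i)] If $\uP$ is an $n$-system with $\kappa(\uP)>k$, then
$gK\cap\cD(\uP)=\emptyset$.
\item[(ii)] If $\uP$ is an $n$-system with $\kappa(\uP)<k$, then
$gK\cap\cD(\uP)\ne\emptyset$. For every non-empty family $\cF$ of such systems,
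\begin{align*}
 \dim_H\big(gK\cap\cD(\cF)\big)&=k-\inf_{\uP\in\cF}\kappa(\uP),\\
 \dim_P\big(gK\cap\cD(\cF)\big)&=\sup_{\uP\in\cF}\pi_k(\uP).
\end{align*}
\item[(iii)] The union of the sets $gK\cap\cD(\uP)$ with $\kappa(\uP)=k$ has
Hausdorff dimension $0$.
\end{itemize}
\end{theorem}

One null set serves for all $n$-systems, although there are uncountably many.
This is what makes it possible to determine spectra of exponents on $gK$.

We give two applications. A point $\theta$ is \emph{totally irrational} if the
coordinates of $\uu_\theta$ are linearly independent over $\bQ$. Its uniform
exponent $\htau(\theta)$ is the supremum of the $\tau$ for which
$\|\ux\|\le X$, $|\ux\cdot\uu_\theta|\le X^{-\tau}$ has a non-zero integer
solution for all large $X$. The point is \emph{singular} if, for each $c>0$, the
same holds with $cX^{-d}$ in place of $X^{-\tau}$.

\begin{corollary}
\label{cor:sing}
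Let $d\ge2$ and let $(K,G)$ be admissible of dimension $k$. For almost every
$g\in G$, the set of totally irrational singular points of $gK$ is empty if
$k<d/(d+1)$, and has Hausdorff dimension $k-d/(d+1)$ if $k>d/(d+1)$.
\end{corollary}

\begin{corollary}
\label{cor:quarter}
Let $d\ge2$ and let $(K,G)$ be admissible of dimension $1$. For almost every
$g\in G$, the set of values of $\htau$ at the totally irrational points of $gK$
is either $[d,d+1/4)$ or $[d,d+1/4]$.
\end{corollary}

For $K=\bR^d$, Theorem \ref{thm} is a form of the variational principle of
\cite{DFSU} for one linear form, and Corollary \ref{cor:sing} is due to Cheung
\cite{Ch2011} and Cheung and Chevallier \cite{CC2016}. On proper subsets much less
was known. Kleinbock, Moshchevitin and Weiss \cite{KMW} construct totally
irrational singular points on analytic submanifolds of dimension at least two
and on certain fractals. Khalil \cite{Kh2020} and Shah and Yang \cite{SY} bound
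their dimension from above on self-similar sets and on affine subspaces.
Moshchevitin \cite{Mo2026} has recently found such points on the graphs of
polynomials of degree at least three with rational coefficients.

The theorem does not settle the problem for any particular curve, and it does
not decide which systems of cost exactly $k$ occur. The words ``almost every''
cannot be removed. Indeed, the extremal numbers of Roy \cite{Ro2004} give points
of the parabola $y=x^2$ with $\htau=(3+\sqrt5)/2$, whereas $\htau\le9/4$ at all
totally irrational points of almost every translate of it.

The formula for the Hausdorff dimension is the one suggested by \cite{DFSU} and
the intersection theorems of Marstrand, Kahane and Mattila (see \cite{Ma1995}).
Those theorems treat one pair of sets at a time. The formula for the packing
dimension is of another nature: it is not obtained by subtracting $d-k$ from the
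dimension in $\bR^d$, as we show at the end of Section \ref{sec:cor}.

Section \ref{sec:prelim} gathers preliminary results. In Section \ref{sec:block}
we merge nearby components of a system by a convex hull construction, in the
spirit of the perturbations of templates in \cite{DFSU}. Section \ref{sec:vol}
contains the volume estimate behind the upper bounds. In Section \ref{sec:inv}
we construct a measure on each set $\cD(\uP)$, in such a way that these measures
form a family of small metric entropy. Section \ref{sec:slice} shows that all
members of such a family can be sliced at once by almost every $gK$. The use of
a small net at each scale is inspired by Shmerkin and Suomala \cite{ShS}, and the
case of curves relies on a theorem of Ko, Lee and Oh \cite{KLO}. The theorem and
its corollaries are proved in the last two sections.

\section{Systems and covolumes}
\label{sec:prelim}

Two $n$-systems are \emph{equivalent} if their difference is bounded. For
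$\delta>0$, we say that $\uP$ is \emph{$\delta$-integral} if it is linear between
consecutive multiples of $\delta$. It then takes values in $\delta\bZ^n$ at these
multiples. The $\delta$-integral systems have at most $n^{T/\delta+1}$ distinct
restrictions to $[0,T]$. We use Roy's theorem in the following form.

\begin{theorem}[Roy]
\label{thm:roy}
Let $\delta>0$. Each $n$-system is equivalent to a $\delta$-integral one, and each
$\theta\in\bR^d$ lies in $\cD(\uP)$ for some $\delta$-integral $\uP$.
\end{theorem}

This is \cite[Proposition 7.1 and Theorem 1.3]{Ro2015}, since a rigid system of
mesh $\delta$, extended to $[0,\infty)$ as in the proof of
\cite[Theorem 8.1]{Ro2015}, is $\delta$-integral.

\begin{lemma}
\label{lem:inv}
Equivalent systems have the same cost and, if it is less than $k$, the same value
of $\pi_k$.
\end{lemma}

\begin{proof}
Suppose that $\|\uP-\tilde\uP\|_\infty\le B$, and let $\Delta>0$. Let $E_j$ be the
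set of $q$ at which $\tilde P_{j+1}-\tilde P_j>\Delta+2B$, the function
$\tilde M_j$ has slope $0$, and $M_j$ has slope $1$. Suppose that $q_1<q_2$ belong
to $E_j$ and that $q_2-q_1\le\Delta$. The differences $P_{j+1}-P_j$ and
$\tilde P_{j+1}-\tilde P_j$ are $1$-Lipschitz, so they are positive on
$[q_1,q_2]$. By convexity, $M_j$ has slope $1$ and $\tilde M_j$ has slope $0$ on
this interval, whence $q_2-q_1\le2nB$. Thus $E_j\cap[0,q]$ has measure at most
$2nB(q/\Delta+1)$. Outside $E_1\cup\dots\cup E_{n-1}$ we have
$\tilde c_{\Delta+2B}\le c_\Delta$, and so
\[
 C_{\Delta+2B}(\tilde\uP,q)\le C_\Delta(\uP,q)+2n^3B(q/\Delta+1).
\]
This gives $\kappa(\tilde\uP)\le\kappa(\uP)$. If $\kappa(\uP)<k$ and $\Delta$ is
large, then $S_\Delta(\uP,t)\ge(k-\kappa(\uP))t/2$ for large $t$. For those $t$ we
get $S_{\Delta+2B}(\tilde\uP,t)\ge(1-O(1/\Delta))S_\Delta(\uP,t)$, and therefore
$\pi_k(\tilde\uP)\ge\pi_k(\uP)$. We conclude by symmetry.
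\end{proof}

The norms vary slowly with the point:
\begin{equation}
\label{eq:compare}
 \|\ux\|_{\theta',q}\le\big(1+e^q\|\theta-\theta'\|\big)\|\ux\|_{\theta,q}.
\end{equation}
Let $V$ be a subspace of $\bR^n$ defined over $\bQ$, and let $\ux_1,\dots,\ux_j$ be
a basis of $V\cap\bZ^n$. We put
\[
 H(V)=\|\ux'_1\wedge\cdots\wedge\ux'_j\|,\qquad
 Z(V)=\{\theta\,;\,\ux\cdot\uu_\theta=0\text{ for all }\ux\in V\},
\]
with $H(0)=1$. We denote by $m(V,\theta,q)$ the logarithm of the covolume of
$V\cap\bZ^n$ for the norm $\|\ \|_{\theta,q}$. Thus $m(\bR^n,\theta,q)=q$.

\begin{lemma}
\label{lem:covol}
If $H(V)=0$, then $m(V,\theta,q)-q$ is independent of $q$. Otherwise $Z(V)$ is an
affine subspace of codimension $j$, its distance to $\theta$ is the norm of the
linear form $\ux\mapsto\ux\cdot\uu_\theta$ on $V$ with respect to $\|\ux'\|$, and
\[
 m(V,\theta,q)=\log H(V)+\tfrac12\log\big(1+e^{2q}\dist(\theta,Z(V))^2\big).
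\]
\end{lemma}

\begin{proof}
In the first case $V$ contains $(1,0,\dots,0)$ and the claim is clear. In the
second, choose a basis $\ux_1,\dots,\ux_j$ of $V$ over $\bR$ for which
$\ux'_1,\dots,\ux'_j$ are orthonormal. The vector
$w=(\ux_i\cdot\uu_\theta)_{i\le j}$ has norm $\dist(\theta,Z(V))$, and the Gram
matrix of this basis is $I+e^{2q}ww^{t}$.
\end{proof}

\begin{lemma}
\label{lem:flag}
Let $0=\Gamma_0\subset\dots\subset\Gamma_\ell$ be primitive subgroups of ranks
$0,\dots,\ell$ of a Euclidean lattice $\Gamma_\ell$, with covolumes $e^{m_j}$.
Suppose that $|m_j-m_{j-1}-R_j|\le c$ for each $j$, where $R_1\le\dots\le R_\ell$.
Then the logarithm of the $j$-th minimum of $\Gamma_\ell$ differs from $R_j$ by at
most $c+\log\ell$.
\end{lemma}

\begin{proof}
A vector outside $\Gamma_{j-1}$ has norm at least
$\min_{i\ge j}e^{m_i-m_{i-1}}$. Conversely, size reduction of a basis adapted to
the flag gives a basis of $\Gamma_j$ with norms at most
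$\ell\max_{i\le j}e^{m_i-m_{i-1}}$.
\end{proof}

\section{Block systems}
\label{sec:block}

Let $\uP$ be a $\delta$-integral $n$-system and let $\Delta$ be a positive multiple
of $2\delta$. Put $M_0=0$ and
\[
 M_j^*(q)=M_j(q)+\Delta j(n-j)/2\qquad(0\le j\le n).
\]
For each $q$, let $N_0(q),\dots,N_n(q)$ be the largest convex sequence with
$N_j(q)\le M^*_j(q)$ for all $j$, and put $R_j=N_j-N_{j-1}$. We call
$\uR=(R_1,\dots,R_n)$ the \emph{block system} attached to $\uP$ and $\Delta$. Since
$M_j\le N_j\le M_j^*$, the difference $\uR-\uP$ is bounded. Moreover
$R_1\le\dots\le R_n$, $N_n(q)=q$ and $\uR(0)=0$. We put $\tau=\delta/n!$ and
$q_i=i\tau$, and we call $[q_i,q_{i+1}]$ the \emph{$i$-th step}.

\begin{lemma}
\label{lem:block}
There are integers $0\le a_i<b_i\le n$ $(i\ge0)$, determined by the restriction of
$\uP$ to the $i$-th step, with the following properties.
\begin{itemize}
\item[1)] On the $i$-th step, $R_{a_i+1},\dots,R_{b_i}$ coincide and have slope
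$1/(b_i-a_i)$, while the other components of $\uR$ are constant.
\item[2)] We have $a_i\le c_\Delta(q)$ for $q_i<q<q_{i+1}$.
\item[3)] We have $a_{i+1}<b_i$.
\end{itemize}
\end{lemma}

\begin{proof}
Call $j$ a vertex at $q$ if $j\in\{0,n\}$ or if
\[
 (b-j)M_a^*(q)+(j-a)M_b^*(q)-(b-a)M_j^*(q)>0\quad\text{whenever }a<j<b.
\]
Then $N_j=M_j^*$ at each vertex, and $N_j$ is an affine function of $j$ between
consecutive vertices. The left hand side takes values in $\delta\bZ$ at multiples
of $\delta$. Between them it has an integer slope of absolute value at most $n$.
So the set of vertices is constant inside each step, as is the index $r$. Let
$a_i<b_i$ be the consecutive vertices with $a_i<r\le b_i$. As $M_j^*$ has slope $0$
for $j<r$ and slope $1$ for $j\ge r$, we obtain 1).

The choice $a=j-1$, $b=j+1$ shows that $P_{j+1}-P_j>\Delta$ at each vertex
$j\ne0,n$. This gives 2). Finally, suppose that $j=a_{i+1}\ge b_i$. Then $M_j$
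changes slope from $1$ to $0$ at $q_{i+1}$, although $P_{j+1}-P_j\ge\Delta$ at that
point. This contradicts convexity.
\end{proof}

\section{A volume estimate}
\label{sec:vol}

For an $n$-system $\uP$, we put
\[
 E(\uP,B,T)=\{\theta\in\bR^d\,;\,\|\uL_\theta(q)-\uP(q)\|_\infty\le B
 \text{ for }0\le q\le T\}.
\]

\begin{proposition}
\label{prop:vol}
Let $B,\epsilon>0$ and let $\Omega\subset\bR^d$ be a ball. There exist $\Delta$ and
$c$ such that, for each $n$-system $\uP$ and each $T\ge0$, the set
$\Omega\cap E(\uP,B,T)$ has volume at most $c\exp(\epsilon T-C_\Delta(\uP,T))$.
\end{proposition}

\begin{proof}
Write $E=E(\uP,B,T)$. Let $\rho$ be large and let $I=[q,q+\rho]\subseteq[0,T]$. Let
$j=j(I)$ be the largest index such that, on $I$, the function $M_j$ is constant
and $P_{j+1}-P_j>2B+3$. If there is none, put $j=0$. We claim that the part of $E$
in any ball of radius $e^{-q}$ is covered by $c_1e^{(d-j)\rho}$ balls of radius
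$e^{-q-\rho}$, where $c_1$ depends only on $n$ and $B$.

We may assume that $j\ge1$. For $\theta\in E$ and $t\in I$, the $j$-th and
$(j+1)$-th minima have ratio greater than $9$. So the vectors which realize the
first $j$ minima span a well-defined subspace $V$. It is locally constant, hence
constant, in $t$. By \eqref{eq:compare} at $t=q$, it is the same for all points
of $E$ in the given ball. By Minkowski's second theorem,
$m(V,\theta,t)-M_j(t)$ is bounded on $I$ in terms of $n$ and $B$. So the same is
true of $m(V,\theta,q+\rho)-m(V,\theta,q)$. For $\rho$ large, Lemma \ref{lem:covol}
then gives $H(V)\ne0$ and $\dist(\theta,Z(V))\ll_{n,B}e^{-q-\rho}$. This proves the
claim.

Fix such a $\rho$ with $c_1\le e^{\epsilon\rho/2}$. Applying the claim successively to
the intervals $I_i=[i\rho,(i+1)\rho]$ contained in $[0,T]$, we find that
$\Omega\cap E$ has volume
\[
 \ll\exp\Big(\epsilon T/2-\rho\sum_ij(I_i)\Big).
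\]
Let $\Delta>\rho+2B+3$. Call $I_i$ bad for $j$ if $c_\Delta(t)=j>j(I_i)$ at some
interior point $t$. In that case $M_j$ is convex and not constant on $I_i$. So it
has slope $1$ from the end of $I_i$ up to $t+\Delta$ at least. Thus at most
$T/\Delta+1$ intervals are bad for $j$, and
\[
 C_\Delta(\uP,T)\le\rho\sum_ij(I_i)+n^2\rho(T/\Delta+2).
\]
It remains to take $\Delta\ge2n^2\rho/\epsilon$.
\end{proof}

\section{The inverse problem with measures}
\label{sec:inv}

For compactly supported probability measures on $\bR^d$, let $W(\mu,\mu')$ denote
the supremum of $|\int f\,d\mu-\int f\,d\mu'|$ over the $1$-Lipschitz functions
$f$. This section proves the following result.

\begin{proposition}
\label{prop:meas}
Let $\epsilon>0$, let $\delta$ be large enough in terms of $n$ and $\epsilon$, and let
$\Delta$ be a positive multiple of $2\delta$. To each $\delta$-integral $n$-system
$\uP$ one can attach a probability measure $\mu_\uP$ so that, with implied
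constants depending only on $n$ and $\delta$,
\begin{itemize}
\item[1)] $\supp(\mu_\uP)\subseteq\cD(\uP)\cap B(0,2)$,
\item[2)] $\mu_\uP(B(x,e^{-T}))\ll\exp(C_\Delta(\uP,T)-dT+\epsilon T)$ for all $x$ and
$T\ge0$,
\item[3)] $W(\mu_\uP,\mu_{\tilde\uP})\ll e^{-T}$ if $\uP=\tilde\uP$ on $[0,T]$.
\end{itemize}
\end{proposition}

Like Roy's construction, ours updates a flag of rational subspaces. To have many
choices at each step, we use the equidistribution of expanding horospheres
\cite[Proposition 2.2.1]{KM}, in the following form. For $\ell\ge2$, let $X$ be the
space of lattices of covolume $1$ in $\bR\times\bR^{\ell-1}$, and put
\[
 g_{\tau,y}(s,z)=e^{-\tau/\ell}\big(e^\tau(s+y\cdot z),z\big).
\]
Fix a compact subset of $X$, a non-empty open subset $O$ of $X$ and a ball of
$\bR^{\ell-1}$. Then the set of $y$ in the ball with $g_{\tau,y}\Gamma\in O$ has volume
bounded below by a positive constant, for all large $\tau$ and all $\Gamma$ in the
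compact set.

For $y\in\bR^m$, we denote by $\phi_y$ the linear form $(s,z)\mapsto s+y\cdot z$ on
$\bR\times\bR^m$. When $m=0$, volume means counting measure.

\begin{lemma}
\label{lem:step}
Let $c>0$. There exist $v_0,\tau_0>0$, depending only on $n$ and $c$, with the
following property. Let $m\le d$, $\tau\ge\tau_0$ and $|\beta|\le1$. Let $\Gamma$ be a
discrete subgroup of $\bR\times\bR^m$ of rank $\ell\ge1$ whose successive minima lie
in $[e^{-c},e^c]$. Then, for $y$ in a subset of volume at least $v_0$ of the unit
ball of $\bR^m$,
\begin{itemize}
\item[(a)] the restriction of $\phi_y$ to the span of $\Gamma$ has norm at least
$1/4$,
\item[(b)] $\Gamma$ has a basis $(s_j,z_j)_{1\le j\le\ell}$ such that
\[
 \big|\log\|z_1\wedge\dots\wedge z_j\|-j\tau/\ell-\beta\big|\le1\qquad(1\le j<\ell)
\]
and such that $|\phi_y(s,z)|\le e^{-\tau}\|z\|$ on the span of the first $\ell-1$
basis vectors.
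\end{itemize}
\end{lemma}

\begin{proof}
Let $F$ be the span of $\Gamma$. Choose a unit vector $(s,z)\in F$ with $s\ge0$, and
put $y_0=z/2$ and $\phi=\phi_{y_0}$. Then $\phi(s,z)=s+(1-s^2)/2\ge1/2$. The
projection to $\bR^m$ maps $F\cap\ker\phi$ bijectively onto a subspace $U$ of
dimension $\ell-1$. For any $w=(s,z)\in F$, let $\psi(w)$ be the orthogonal
projection of $z$ on $U$. Since $z-\psi(w)$ vanishes on $F\cap\ker\phi$, we have
\[
 z=\psi(w)+\phi(w)z_0\qquad(w\in F)
\]
for some $z_0\in U^\perp$ with $\|z_0\|\le2$. Also $s=\phi(w)-y_0\cdot z$. So
$(\phi,\psi)\colon F\to\bR\times U$ and its inverse have absolutely bounded norms.

Put $\rho=1/(100n)$ and consider $y=y_0+y_1+y_2$, where $y_1\in U$ and
$y_2\in U^\perp$ have norm at most $\rho$. These points lie in the unit ball and
satisfy (a). If $\ell=1$, we are done. Suppose that $\ell\ge2$, and fix $y_2$. On $F$
we have
\[
 \phi_y=\lambda\phi+y_1\cdot\psi,\qquad\lambda=1+y_2\cdot z_0\in[1/2,2].
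\]
The image $\Gamma'$ of $\Gamma$ under $(\lambda\phi,\psi)$ is a lattice of
$\bR\times U$. It stays in a compact set depending only on $n$ and $c$.

Consider the lattices having a basis $(\sigma_j,\zeta_j)$ such that
$|\log\|\zeta_1\wedge\dots\wedge\zeta_j\|-\beta|<1/2$ for $j<\ell$, and such that
$|\sigma|<\|\zeta\|$ for each non-zero $(\sigma,\zeta)$ in the span of the first
$\ell-1$ vectors. This condition is open jointly in the lattice and $\beta$. It is
satisfied by a rectangular lattice of any given covolume. The covolume of
$\Gamma'$ and the number $\beta$ range over compact sets. So, after scaling to
covolume $1$, we need only finitely many open sets $O$ in the statement recalled
above. Hence, for $\tau$ large, $g_{\tau,y_1}\Gamma'$ satisfies this condition for a set
of $y_1$ whose volume is bounded below.

For such $y_1$, take the corresponding basis of $\Gamma$. On the span of its first
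$\ell-1$ vectors we have $|\phi_y|\le e^{-\tau}\|\psi\|$. If $e^{-\tau}\le\rho$, this
gives $|\phi|\le4\rho\|\psi\|$, and so $\|\psi\|\le\|z\|\le(1+8\rho)\|\psi\|$ there. As
$(1+8\rho)^n<e^{1/2}$, we obtain (b). We conclude by integrating over $y_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:meas}]
We use the notation of Section \ref{sec:block}, with $b_{-1}=n$. We take
$c=8+\log n$ in Lemma \ref{lem:step} and assume that $\tau\ge\max\{\tau_0,\log32\}$.
We construct points $\theta_0,\theta'_0,\theta_1,\theta'_1,\dots$ with
\begin{equation}
\label{eq:moves}
 \|\theta'_i-\theta_i\|\le e^{-q_i}\et\|\theta_{i+1}-\theta'_i\|\le e^{-q_{i+1}}.
\end{equation}
All points following $\theta_i$ then lie within $2e^{-q_i}$ of it, and all points
following $\theta'_i$ lie within $3e^{-q_{i+1}}$ of it. Together with $\theta_i$, we
construct a complete flag $0=V_0\subset\dots\subset V_n=\bR^n$ defined over $\bQ$
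with the following properties.
\begin{itemize}
\item[(I)] For $0\le j<b_{i-1}$, we have $\theta_i\in Z(V_j)$ and
$|\log H(V_j)-N_j(q_i)|\le1$.
\item[(II)] For $b_{i-1}\le j<n$, there is $h<i$ such that $N_j$ has slope $1$ on
$[q_h,q_i]$ and
\[
 |\log H(V_j)-N_j(q_h)|\le1,\qquad 1/4\le e^{q_h}\dist(\theta'_h,Z(V_j))\le1.
\]
\end{itemize}
In case (II) we have $1/8\le e^{q_h}\dist(\theta_i,Z(V_j))\le2$. So, by Lemma
\ref{lem:covol}, these properties imply
\begin{equation}
\label{eq:track}
 |m(V_j,\theta_i,q_i)-N_j(q_i)|\le4\qquad(0\le j\le n).
\end{equation}
We start with $\theta_0=0$. For $j<n$, we take for $V_j$ the span of the first $j$
coordinate vectors of $0\times\bR^d$.

Suppose that stage $i$ has been reached. Put $a=a_i$, $b=b_i$ and $\ell=b-a$. Since
$a<b_{i-1}$, we have $Z(V_a)=\theta_i+Y$ for a vector space $Y$ of dimension $d-a$.
Let $\mathrm{pr}$ denote the orthogonal projection on $Y$. The map
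\[
 \ux\longmapsto\big(e^{q_i}\ux\cdot\uu_{\theta_i},\ \mathrm{pr}(\ux')\big)
\]
identifies $\bR^n/V_a$, with the quotient of the norm $\|\ \|_{\theta_i,q_i}$,
isometrically with $\bR\times Y$. Let $\Gamma$ be $e^{-R_b(q_i)}$ times the image of
$V_b\cap\bZ^n$. As $R_{a+1}(q_i)=\dots=R_b(q_i)$, its minima lie in
$[e^{-c},e^c]$ by \eqref{eq:track} and Lemma \ref{lem:flag}. We apply Lemma
\ref{lem:step} with
\[
 \beta=N_a(q_i)-\log H(V_a).
\]
This choice of $\beta$ prevents errors from accumulating. For a point $y$ given by
the lemma, we put $\theta'_i=\theta_i+e^{-q_i}y\in Z(V_a)$. For $0<j<\ell$, we replace
$V_{a+j}$ by the preimage of the span of the first $j$ vectors of the basis in
(b). We keep the other subspaces. Since
$N_{a+j}(q_{i+1})=N_a(q_i)+jR_b(q_i)+j\tau/\ell$, the new subspaces satisfy
\[
 |\log H(V_{a+j})-N_{a+j}(q_{i+1})|\le1.
\]
By (b) and Lemma \ref{lem:covol}, we also have
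$\dist(\theta'_i,Z(V_{b-1}))\le e^{-q_{i+1}}$. Let $\theta_{i+1}$ be the point of
$Z(V_{b-1})$ closest to $\theta'_i$. Then \eqref{eq:moves} holds. So does (I) at
stage $i+1$, because $N_0,\dots,N_a$ are constant on the $i$-th step.

For $b\le j<n$, the function $N_j$ has slope $1$ on that step. If $j\ge b_{i-1}$,
then (II) persists with the same $h$. Otherwise
$\theta_i\in Z(V_j)\subseteq Z(V_b)$, and (a) gives
\[
 e^{-q_i}/4\le\dist(\theta'_i,Z(V_b))\le\dist(\theta'_i,Z(V_j))\le e^{-q_i},
\]
so (II) holds with $h=i$. This completes the induction.

The points $\theta_i$ converge to some $\theta\in B(0,2)$. By \eqref{eq:compare},
\eqref{eq:track} and Lemma \ref{lem:flag}, the difference $\uL_\theta-\uR$ is
bounded at the points $q_i$. Both maps are Lipschitz, so $\theta\in\cD(\uP)$.

At each stage we fix a maximal $10e^{-\tau}$-separated set of admissible points
$y$, and a basis for each of them, in a way that depends only on the earlier
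choices and on the restriction of $\uP$ to $[0,q_{i+1}]$. This set has at least
$20^{-d}v_0e^{(d-a_i)\tau}$ elements. As $v_0$ does not depend on $\tau$, this is at
least $e^{(d-a_i-\epsilon)\tau}$ when $\delta$ is large. We choose $y$ uniformly at
random in that set, and we let $\mu_\uP$ be the law of $\theta$. The possible limits
form a compact set, so 1) holds.

Two limits for which the choices first differ at step $h$ are at distance at
least $4e^{-q_{h+1}}$. So the limits in a ball of radius $e^{-q_i}$ share their
first $i$ choices, and the ball has measure at most
\[
 \prod_{h<i}e^{(a_h-d+\epsilon)\tau}\le\exp(C_\Delta(\uP,q_i)-dq_i+\epsilon q_i)
\]
by Lemma \ref{lem:block}. This gives 2). Finally, if two systems agree on
$[0,q_i]$, they give the same law to $\theta_i$. As
$\|\theta-\theta_i\|\le2e^{-q_i}$, this gives 3).
\end{proof}

\section{Slicing a family of measures}
\label{sec:slice}

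Let $(K,G)$ be admissible of dimension $k$, let $0<k'<k$, and put
$p=2d/(2d-1)$. The conjugate exponent is $2d$, and $p/(2d)=p-1$. For $R\ge2$, let
$G_R$ be the set of elements of $G$ whose ratio lies in $[1/R,R]$. We write
$\sigma_g$ for the image of a measure $\sigma$ under $g$.

\begin{lemma}
\label{lem:smooth}
There is a probability measure $\sigma$ on a compact subset of $K$ such that
$\sigma(B(x,r))\ll r^{k'}$ for all $x$ and $r$, and
\[
 \int_{G_R}\Big|\int\big(f(x)-f(x-h)\big)\,d\sigma_g(x)\Big|^pdg
 \ll_R\|h\|^{k'(p-1)}\|f\|_p^p
\]
for all $f\in C_c^\infty(\bR^d)$ and all $h$ with $\|h\|\le1$.
\end{lemma}

\begin{proof}
In case (a) of Definition \ref{def:adm}, we take $\sigma$ from Frostman's lemma. In
the other cases we take a smooth density on a small piece of $K$ where the
curvature, or the determinant, does not vanish. Put $\cA f(g)=\int f\,d\sigma_g$,
and let $(\Pi_j)_{j\ge0}$ be a smooth Littlewood--Paley decomposition. We claim
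that
\begin{equation}
\label{eq:LP}
 \|\cA\Pi_jf\|_{L^p(G_R)}\ll2^{-jk'/(2d)}\|f\|_p.
\end{equation}
The operator $\cA$ is bounded on $L^1$. In case (b), stationary phase gives
$|\hat\sigma(\xi)|^2\ll\|\xi\|^{-k}$. In case (a), for $\|\xi\|\ge1$, the mean of
$|\hat\sigma_g(\xi)|^2$ over the linear part of $g$ is
\[
 \ll\|\xi\|^{-d}\int_{\|\eta\|\le R\|\xi\|}|\hat\sigma(\eta)|^2d\eta\ll\|\xi\|^{-k'}
\]
by Plancherel's formula and the bound on balls. In both cases $\cA\Pi_j$ has norm
$\ll2^{-jk'/2}$ on $L^2$, and \eqref{eq:LP} follows by interpolation. Case (c) with
$d=2$ is contained in (b). For $d\ge3$, Ko, Lee and Oh \cite[Theorem 1.1]{KLO} show
that convolution with $\sigma$ maps $L^s$ boundedly to the Sobolev space
$L^s_{1/s}$ for $2(d-1)<s<\infty$. With $s=2d$, this gives \eqref{eq:LP} by
duality.

After smooth localization to frequencies of size about $2^j$, the function
$f(x)-f(x-h)$ has $L^p$ norm $\ll\min\{1,2^j\|h\|\}\|f\|_p$. Since $0<k'/(2d)<1$,
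summing \eqref{eq:LP} over $j$ gives the result.
\end{proof}

\begin{proposition}
\label{prop:slice}
Let $\epsilon>0$ and let $\cM$ be a set of probability measures on $B(0,2)$.
Suppose that, for each $T\ge0$, it is covered by $O(e^{\epsilon T})$ sets of
$W$-diameter $O(e^{-T})$. Then almost every $g\in G$ has the following property.
Let $\mu\in\cM$, and let $\psi$ be a function on the non-negative integers with
$\liminf\psi(T)/T>0$ and
\begin{equation}
\label{eq:frost}
 \sup_x\mu(B(x,e^{-T}))\ll\exp\big(-(d-k'+20d^2\epsilon)T-\psi(T)\big).
\end{equation}
Put $\psi^*(S)=\inf_{T\ge S}\psi(T)$ and $F=gK\cap(\supp(\mu)+\bQ^d)$. Then
\[
 \dim_HF\ge\liminf_{S\to\infty}\frac{\psi^*(S)}S\et
 \dim_PF\ge\limsup_{S\to\infty}\frac{\psi^*(S)}S.
\]
\end{proposition}

\begin{proof}
It suffices to treat the $g\in G_R$ with $\supp(\sigma_g)\subseteq[-R,R]^d$, for a
fixed integer $R$. Let $\lambda_\infty$ be the uniform probability measure on the
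cube $[-R-5,R+5)^d$, and let $\lambda_i$ be the one on its points in $2^{-i}\bZ^d$.
As $W(\lambda_i,\lambda_\infty)\ll2^{-i}$, the set
\[
 \cM'=\{\mu*\lambda_i\,;\,\mu\in\cM,\ 0\le i<\infty\}
\]
satisfies the covering hypothesis with $2\epsilon$ in place of $\epsilon$.

Let $\phi$ be a smooth probability density on the unit ball. Put
$\phi_T(x)=e^{dT}\phi(e^Tx)$ and $\Phi_T=\phi_T*\phi_{T+1}*\cdots$. Then
$\Phi_T(x)=e^{dT}\Phi_0(e^Tx)$, where $\Phi_0$ is a smooth probability density on
$B(0,2)$, and $\Phi_{T-1}=\phi_{T-1}*\Phi_T$. Choose $\chi\ge0$ in $C_c^\infty$ with
$\sum_{z\in\bZ^d}\chi(x-z)=1$, and put $\chi_{S,z}(x)=\chi(e^Sx-z)$. For
$\omega\in\cM'$ and integers $0\le S\le T$, we define
\[
 X_{S,T}(\omega,g)=\Big(\int(\chi_{S,z}\,\omega)*\Phi_T\ d\sigma_g\Big)_{z\in\bZ^d},
 \qquad D_T(\omega)=e^{-k'T}\|\omega*\Phi_T\|_\infty .
\]

\smallskip
\noindent\emph{A uniform estimate.}
The functions $f_z=(\chi_{S,z}\,\omega)*\Phi_T$ are non-negative with sum
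$\omega*\Phi_T$. So $\sum_z\|f_z\|_p^p\le\|\omega*\Phi_T\|_\infty^{p-1}$. We apply Lemma
\ref{lem:smooth} to each $f_z$ and average over $h$ with density $\phi_{T-1}$. For
$S<T$, this gives
\[
 \int_{G_R}\|X_{S,T}-X_{S,T-1}\|_{\ell^p}^p\,dg\ll D_T(\omega)^{p-1}.
\]
Choose a subset $\cM_T$ of $\cM'$ with $O(e^{(6d+2)\epsilon T})$ elements such that each
element of $\cM'$ is within $O(e^{-(3d+1)T})$ of it. The series
\[
 \sum_{T\ge1}\ \sum_{S<T}\ \sum_{\omega\in\cM_T}
 e^{-(6d+3)\epsilon T}D_T(\omega)^{1-p}\,\|X_{S,T}-X_{S,T-1}\|_{\ell^p}^p
\]
is integrable over $G_R$, so it converges for almost every $g$. Fix such a $g$.
Then
\begin{equation}
\label{eq:incr}
 \|X_{S,T}-X_{S,T-1}\|_{\ell^p}\ll e^{(6d+3)\epsilon T}D_T(\omega)^{1/(2d)}
\end{equation}
for all $S<T$ and all $\omega\in\cM_T$. As functions of $\omega$, the left hand side and
$D_T$ are Lipschitz for $W$ with constant $O(e^{(2d+1)T})$. Moreover
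$D_T(\omega)\gg e^{-dT}$. So \eqref{eq:incr} holds for all $\omega\in\cM'$, with a
constant independent of $\omega$, $S$ and $T$.

\smallskip
\noindent\emph{Construction of the slice.}
Let $\mu$ and $\psi$ satisfy \eqref{eq:frost}, and let $\omega=\mu*\lambda_i$. Then
$D_T(\omega)\ll\exp(-20d^2\epsilon T-\psi(T))$, and so
\begin{equation}
\label{eq:incr2}
 \|X_{S,T}-X_{S,T-1}\|_{\ell^p}\ll e^{-\epsilon T-\psi(T)/(2d)}
\end{equation}
uniformly in $i$. Put $\nu_T=(\omega*\Phi_T)\,\sigma_g$. Its total mass $|\nu_T|$ is the sum
of the coordinates of $X_{0,T}$, of which boundedly many are non-zero. Let
$c_0=(2R+10)^{-d}$. By \eqref{eq:incr2} the masses converge, and there is $T_1$,
independent of $i$, such that $|\nu_T|\ge|\nu_{T_1}|-c_0/3$ for all $T\ge T_1$. As
$i\to\infty$, the function $\omega*\Phi_{T_1}$ tends uniformly to
$\mu*\lambda_\infty*\Phi_{T_1}$, which equals $c_0$ on $[-R,R]^d$. We fix $i$ so large
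that $|\nu_{T_1}|\ge2c_0/3$. A weak limit $\nu$ of a subsequence of $(\nu_T)$ is then a
non-zero measure, supported in $\supp(\sigma_g)\cap\supp(\omega)\subseteq F$.

\smallskip
\noindent\emph{Dimension of the slice.}
By the bound on $\sigma$ for balls, the coordinates of $X_{S,S}$ are
$\ll D_S(\omega)$. Their sum is $|\nu_S|\ll1$. So
$\|X_{S,S}\|_{\ell^p}\ll D_S(\omega)^{1/(2d)}$. With \eqref{eq:incr2}, this shows that
$X_{S,T}$ converges as $T\to\infty$ to a vector $X_S$ with
\[
 \|X_S\|_{\ell^p}^p\ll e^{-(p-1)\psi^*(S)}.
\]
The $\nu$-measure of a ball $B(x,e^{-S})$ is at most the sum of the coordinates of
$X_S$ whose index $z$ is within a bounded distance of $e^Sx$. Therefore
\[
 \int\nu(B(x,e^{-S}))^{p-1}d\nu(x)\ll e^{-(p-1)\psi^*(S)}.
\]
By the Borel--Cantelli lemma, $\nu(B(x,e^{-S}))\le e^{-\psi^*(S)+o(S)}$ for
$\nu$-almost every $x$. This bounds from below the lower and upper local dimensions
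of $\nu$, and hence the Hausdorff and packing dimensions of its support
\cite[Proposition 2.3]{Fa1997}.
\end{proof}

\section{Proof of Theorem \ref{thm}}
\label{sec:proof}

We let $\epsilon$ run through the numbers $1/2,1/3,\dots$. For each of them we fix
$\delta$ so large that $n^{1/\delta}\le e^\epsilon$ and that Proposition \ref{prop:meas}
applies. Only countably many null sets are discarded below.

\subsection*{Lower bounds}
For each $\epsilon<k$ and each positive multiple $\Delta$ of $2\delta$, we apply
Proposition \ref{prop:slice} with $k'=k-\epsilon$ to the set of all measures
$\mu_\uP$. The covering hypothesis holds by Proposition \ref{prop:meas} 3). Let $g$
lie outside the resulting null sets.

Let $\uP$ be an $n$-system of cost $\kappa<k$. By Theorem \ref{thm:roy} and Lemma
\ref{lem:inv}, we may replace it by an equivalent $\delta$-integral system. Then
$\mu_\uP$ satisfies \eqref{eq:frost} with
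\[
 \psi(T)=S_\Delta(\uP,T)-(20d^2+2)\epsilon T.
\]
If $\Delta$ is large, we have $S_\Delta(\uP,T)\ge(k-\kappa)T/2$ for large $T$. Then
$\psi(T)\ge(1-\epsilon')S_\Delta(\uP,T)$, where
$\epsilon'=(40d^2+4)\epsilon/(k-\kappa)$ is less than $1$ for small $\epsilon$.
Translating $\theta$ by a rational vector amounts to replacing $\bZ^n$ by a
commensurable lattice, so $\supp(\mu_\uP)+\bQ^d\subseteq\cD(\uP)$. Letting
$\Delta\to\infty$ and then $\epsilon\to0$, we obtain
\[
 \dim_H(gK\cap\cD(\uP))\ge k-\kappa>0\et\dim_P(gK\cap\cD(\uP))\ge\pi_k(\uP).
\]

\subsection*{Upper bounds}
Since $\dim_PK=k$, the set $K$ is a countable union of bounded sets $K_0$, each
covered by $O(e^{(k+\epsilon)T})$ balls of radius $e^{-T}$ for every integer $T$. Fix
$K_0$, these coverings, an integer $B$ and a compact subset $G_0$ of $G$. By
\eqref{eq:compare}, there is $B'$ with the following property. If the image of one
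of these balls under $g\in G_0$ meets $E(\uP,B,T)$, then the image of its center
lies in $E(\uP,B',T)$. Let $N(g,\uP,T)$ be the number of centers whose image lies in
that set. Integrating first over translations, Proposition \ref{prop:vol} gives
$\Delta_0$ such that
\[
 \int_{G_0}N(g,\uP,T)\,dg\ll\exp\big(S_{\Delta_0}(\uP,T)+2\epsilon T\big).
\]
Hence, for almost every $g\in G_0$,
\[
 \sum_{T\ge1}\sum_{\uP}N(g,\uP,T)\exp\big(-S_{\Delta_0}(\uP,T)-4\epsilon T\big)<\infty,
\]
where $\uP$ runs through the restrictions to $[0,T]$ of the $\delta$-integral
systems. Since $S_\Delta$ is non-decreasing in $\Delta$, such a $g$ has the following
property.

\smallskip
\begin{itemize}
\item[$(*)$] Let $T\ge1$ be an integer, $X\in\bR$ and $\Delta\ge\Delta_0$. The union of the
sets $gK_0\cap E(\uP,B,T)$, over the $\delta$-integral $\uP$ with
$S_\Delta(\uP,T)\le X$, is covered by $O(e^{X+4\epsilon T})$ balls of radius
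$O(e^{-T})$.
\end{itemize}
\smallskip

Each $\theta\in gK$ lies in some $gK_0$, and in $E(\uP,B,T)$ for all $T$, for some
$B$ and some $\delta$-integral $\uP$. By Lemma \ref{lem:inv}, the numbers
$\kappa(\uP)$ and $\pi_k(\uP)$ depend only on $\theta$.

Let $s\in\bR$. If $\kappa(\uP)\ge k-s$, then $S_{\Delta_0}(\uP,T)\le(s+\epsilon)T$ for
infinitely many $T$. By $(*)$, the corresponding points $\theta$ form a set which is
empty if $s+5\epsilon<0$, and has Hausdorff dimension at most $s+5\epsilon$ otherwise.
Letting $\epsilon\to0$, we get (i), (iii) and the first formula in (ii).

Finally, let $c>0$ and $0<s\le d$, and consider the points with $\kappa(\uP)<k-c$ and
$\pi_k(\uP)\le s$. For each of them there are integers $\Delta\ge\Delta_0$ and $q^*$
such that
\[
 S_\Delta(\uP,q)\ge cq\et\inf_{t\ge q}S_\Delta(\uP,t)<(s+\epsilon)q\qquad(q\ge q^*).
\]
As $S_\Delta$ is $d$-Lipschitz, for each large $q$ there is an integer $T$ with
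$q\le T\le(d+2)q/c$ and $S_\Delta(\uP,T)\le(s+\epsilon)q+d$. By $(*)$, the points with
given $K_0$, $B$, $\Delta$ and $q^*$ form a set of upper box dimension at most
$s+\epsilon+4\epsilon(d+2)/c$. The same bound follows for the packing dimension of
their union. Letting $\epsilon\to0$ and taking the union over $c=1,1/2,\dots$, we get
the second formula in (ii). \qed

\section{Proof of the corollaries}
\label{sec:cor}

We now assume that $n\ge3$. A point of $\cD(\uP)$ is totally irrational if and
only if $P_1$ is unbounded. It is singular if and only if $q/n-P_1(q)\to\infty$. Its
uniform exponent is $\htau(\uP)=\liminf q/P_1(q)-1$ (see \cite[\S1]{Ro2015} and
\cite{DFSU}). So the corollaries reduce to three statements about systems.

\begin{lemma}
\label{lem:example}
Let $\eta\ge0$ and $\gamma>1$ satisfy $\eta\gamma^2<\gamma-1$. There is an $n$-system with
$P_1$ unbounded, $\htau(\uP)=d+\eta$ and
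\[
 1-\kappa(\uP)=\frac{1-\eta\gamma^2/(\gamma-1)}{1+(d+\eta)\gamma}.
\]
\end{lemma}

\begin{proof}
Put $h_i=\gamma^i$ and $\eta'=\eta/(n-2)$, so that $1+\eta'<\gamma$. The $i$-th cycle starts
with $P_1=P_2=h_i$ and $P_3=\dots=P_n=(1+\eta')h_i$. It has four phases:
\begin{itemize}
\item[1)] $P_2$ rises to $(1+\eta')h_i$;
\item[2)] $P_2,\dots,P_n$ rise together to $h_{i+1}$;
\item[3)] $P_3,\dots,P_n$ rise together to $(1+\eta')h_{i+1}$;
\item[4)] $P_1$ rises to $h_{i+1}$.
\end{itemize}
Components rise together by moving in turn, from the highest index to the lowest,
by a common amount at most $1$, as many times as needed. We reach the start of
the first cycle by raising $P_n,\dots,P_1$ in turn. This defines an $n$-system. The
ratio $q/P_1(q)$ is smallest at the end of phase 4), where it equals $n+\eta$.

For $\Delta\ge1$, the function $c_\Delta$ takes the values $1,1,2,0$ in the four phases,
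outside a set of length $O(\Delta)$ in each cycle. Phases 3) and 4) last
$\eta h_{i+1}$ and $h_{i+1}-h_i$. So the ratio $(q-C_\Delta(\uP,q))/q$ is asymptotically
smallest at the end of phase 3). There we have $q=h_i+(d+\eta)h_{i+1}$ and
\[
 q-C_\Delta(\uP,q)=h_i-\eta\sum_{j\le i+1}h_j+o(h_i)
 =\Big(1-\frac{\eta\gamma^2}{\gamma-1}+o(1)\Big)h_i.\qedhere
\]
\end{proof}

In the next two proofs we take $\uP$ to be $1$-integral, as we may, and $\Delta$ to
be an even integer. We use the block system $\uR$ and call $(a_i,b_i)$ the
\emph{moving block} of the $i$-th step. Let $A$ be the continuous function with
$A(0)=0$ and slope $a_i$ on the $i$-th step. Then $A(q)\le C_\Delta(\uP,q)$ by Lemma
\ref{lem:block}. If $q/n-P_1(q)\to\infty$, the block $(0,n)$ occurs only finitely
often.

\begin{lemma}
\label{lem:sing}
If $q/n-P_1(q)\to\infty$, then $\kappa(\uP)\ge d/n$.
\end{lemma}

\begin{proof}
For large $q$, the component $R_n$ moves only in blocks $(a,n)$ with
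$1\le a<n$. Its slope is then $1/(n-a)\le a/d$. So
$A(q)\ge dR_n(q)-O(1)\ge dq/n-O(1)$.
\end{proof}

\begin{lemma}
\label{lem:quarter}
If $P_1$ is unbounded and $\htau(\uP)>d+1/4$, then $\kappa(\uP)>1$.
\end{lemma}

\begin{proof}
Choose $\eta$ with $1/4<\eta<\htau(\uP)-d$ and put $\eta'=\eta/(n-2)$. Choose
$0<\epsilon\le1/(48n)$ such that $\lambda:=1+25n\epsilon<\min\{4\eta,1+\eta\}$. Suppose that
$\kappa(\uP)\le1$. For a suitable $\Delta$ and all large $q$, we then have
\[
 A(q)\le(1+\epsilon)q\et q\ge(n+\eta)R_1(q).
\]

We first compute $q-A(q)$ level by level. Let $y>0$ be different from all the
numbers $R_j(q_i)$. The level $y$ is crossed by finitely many moving blocks
$(a,b)$. The first has $b=n$, the last has $a=0$, and each $b$ after the first is
the preceding $a$. A block needs time $b-a$ to rise by one unit. Thus
\[
 q-A(q)=\int_0^\infty s_q(y)\,dy,\qquad s_q(y)=\sum(1-a)(b-a),
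\]
where the sum is over the crossings of $y$ before time $q$. A large level is
crossed at least twice. Only the last crossing gives a positive term, and the
last two crossings $(b,b')$ and $(0,b)$ give together $b-(b-1)(b'-b)\le1$. Call $y$
\emph{costly} if it is crossed at least twice by blocks with $a\ge1$. Its first
crossing then has $2\le a\le n-1$, is not one of the last two, and gives
$-(a-1)(n-a)\le-(n-2)$. Therefore
\begin{equation}
\label{eq:costly}
 (n-2)\,\big|\{y<R_n(q)\,;\,y\text{ is costly}\}\big|\le R_1(q)+\epsilon q+O(1).
\end{equation}

Next we find costly levels. From some point on, $R_1$ and $R_n$ never move
together. Beyond that point, list the maximal intervals $[t_i,t_i']$ $(i\ge1)$ of
constancy of $R_n$ on which $R_1$ is not constant. Put $Y_i=R_n(t_i)$ and
$h_i=R_1(t_i)$, so that $R_1(t_i')=h_{i+1}$ and $h_i\to\infty$. Let $u_i$ be the end of
the last step of $[t_i,t_i']$ in which $R_1$ moves. The next block has $a\ge1$. By
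Lemma \ref{lem:block} 3), it follows that $R_1(u_i)=R_2(u_i)=h_{i+1}$. So
\[
 (n+\eta)h_{i+1}\le u_i\le2h_{i+1}+(n-2)Y_i,
\]
that is, $Y_i\ge(1+\eta')h_{i+1}$. By the same part of that lemma, the level of the
moving block never jumps upwards. It is $h_{i+1}$ just before $u_i$ and $Y_i$ just
after $t_i'$. So each level in $(h_{i+1},Y_i)$ is crossed between these times by a
block with $a\ge1$. It was also crossed before $t_i$. Hence it is costly.

Let $\nu_i$ be $n-2$ times the measure of
$\bigcup_{2\le j\le i}[h_j,(1+\eta')h_j]$. As $t_i\le nY_i$, the estimate
\eqref{eq:costly} at $q=t_i$ shows that both $(n-2)(Y_i-h_{i+1})$ and $\nu_{i+1}$ are at
most $h_i+\epsilon nY_i+O(1)$. For large $i$, the first bound gives
$Y_i\le3h_{i+1}$. Since $\nu_{i+1}\ge\eta h_{i+1}$, the second gives $h_{i+1}\le8h_i$, and
then $\nu_{i+1}\le\lambda h_i$. With $x_i=\nu_i/h_i$ and $\gamma_i=h_{i+1}/h_i>1$, this
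reads
\begin{equation}
\label{eq:x}
 \gamma_ix_{i+1}\le\lambda.
\end{equation}
On the other hand,
\[
 \nu_{i+1}-\nu_i=\min\{\eta h_{i+1},\ (n-2+\eta)(h_{i+1}-h_i)\}.
\]
If the minimum is the first term, then
$x_{i+1}=x_i/\gamma_i+\eta\ge x_ix_{i+1}/\lambda+\eta$. Since
$x_i(1-x_i/\lambda)\le\lambda/4$ and $0<1-x_i/\lambda\le1$, we get
$x_{i+1}-x_i\ge\eta-\lambda/4>0$. If it is the second term, then
\[
 x_{i+1}-x_i=(n-2+\eta-x_i)(1-1/\gamma_i)\ge(1+\eta-\lambda)(1-1/\gamma_i).
\]
As $h_i\to\infty$, the series $\sum(1-1/\gamma_i)$ diverges. So $x_i\to\infty$, which
contradicts \eqref{eq:x}.
\end{proof}

In Lemma \ref{lem:example}, take $\gamma=1+\sqrt\eta$ and let $\eta>0$ tend to $0$. The
cost then tends to $d/n$. Together with Lemma \ref{lem:sing} and Theorem \ref{thm},
this proves Corollary \ref{cor:sing}. With $\gamma=2$, the same lemma gives a system
of cost less than $1$ for each $\eta\in[0,1/4)$. Together with Lemma
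\ref{lem:quarter} and Theorem \ref{thm}, this proves Corollary \ref{cor:quarter}.

The systems with $\gamma=2$ also illustrate the formula for the packing dimension.
Evaluating at the ends of phases 3) and 4) respectively, we find
\[
 \pi_1(\uP)\le1-4\eta\et\pi_d(\uP)\ge d-1+\frac1{2n+1}.
\]
So, as $\eta\to1/4$, the packing dimension of $\cD(\uP)$ on a generic curve tends to
$0$, while in $\bR^d$ it stays bounded away from $d-1$.

\begin{thebibliography}{99}

\bibitem{Ch2011}
Y.~Cheung, Hausdorff dimension of the set of singular pairs,
\emph{Ann.\ of Math.} \textbf{173} (2011), 127--167.

\bibitem{CC2016}
Y.~Cheung and N.~Chevallier, Hausdorff dimension of singular vectors,
\emph{Duke Math.\ J.} \textbf{165} (2016), 2273--2329.

\bibitem{DFSU}
T.~Das, L.~Fishman, D.~Simmons and M.~Urba\'nski, A variational principle in the
parametric geometry of numbers, \emph{Adv.\ Math.} \textbf{437} (2024), 109435.

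\bibitem{Fa1997}
K.~Falconer, \emph{Techniques in fractal geometry}, Wiley, 1997.

\bibitem{Kh2020}
O.~Khalil, Singular vectors on fractals and projections of self-similar measures,
\emph{Geom.\ Funct.\ Anal.} \textbf{30} (2020), 482--535.

\bibitem{KM}
D.~Kleinbock and G.~Margulis, Bounded orbits of nonquasiunipotent flows on
homogeneous spaces, \emph{Amer.\ Math.\ Soc.\ Transl.\ Ser.~2} \textbf{171} (1996),
141--172.

\bibitem{KMW}
D.~Kleinbock, N.~Moshchevitin and B.~Weiss, Singular vectors on manifolds and
fractals, \emph{Israel J.\ Math.} \textbf{245} (2021), 589--613.

\bibitem{KLO}
H.~Ko, S.~Lee and S.~Oh, Sharp smoothing properties of averages over curves,
\emph{Forum Math.\ Pi} \textbf{11} (2023), e4; arXiv:2105.01628.

\bibitem{Ma1995}
P.~Mattila, \emph{Geometry of sets and measures in Euclidean spaces},
Cambridge University Press, 1995.

\bibitem{Mo2026}
N.~Moshchevitin, Approximation to a real number and its cube by rational numbers,
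arXiv:2611.35899.

\bibitem{Ro2004}
D.~Roy, Approximation to real numbers by cubic algebraic integers I,
\emph{Proc.\ London Math.\ Soc.} \textbf{88} (2004), 42--62.

\bibitem{Ro2015}
D.~Roy, On Schmidt and Summerer parametric geometry of numbers,
\emph{Ann.\ of Math.} \textbf{182} (2015), 739--786.

\bibitem{SS2009}
W.~M.~Schmidt and L.~Summerer, Parametric geometry of numbers and applications,
\emph{Acta Arith.} \textbf{140} (2009), 67--91.

\bibitem{SS2013}
W.~M.~Schmidt and L.~Summerer, Diophantine approximation and parametric geometry
of numbers, \emph{Monatsh.\ Math.} \textbf{169} (2013), 51--104.

\bibitem{SY}
N.~A.~Shah and P.~Yang, An upper bound of the Hausdorff dimension of singular
vectors on affine subspaces, arXiv:2311.05834.

\bibitem{ShS}
P.~Shmerkin and V.~Suomala, Spatially independent martingales, intersections, and
applications, \emph{Mem.\ Amer.\ Math.\ Soc.} \textbf{251} (2018), no.~1195.

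\end{thebibliography}

\end{document}
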